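\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathcal E}
\renewcommand{\O}{\mathcal O}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}

\begin{document}

\title{Lempert domains beyond $\C$-convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Carath\'eodory distance, the Green function and the Lempert function
coincide on a strongly convex domain from which finitely many small caps,
in different complex directions, have been cut off by slightly curved
Levi-flat hypersurfaces. Five caps suffice to produce a Lempert domain
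which is not biholomorphic to a $\C$-convex domain, is not a holomorphic
retract of one in any dimension, and cannot be exhausted by such retracts.
Smoothing gives strongly pseudoconvex examples with real analytic boundary
in every dimension $n\ge2$. They are stable under $\mathcal C^2$
perturbations and approximate every bounded convex domain. In particular,
the converse of Lempert's theorem fails even when convexity is replaced by
$\C$-convexity.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

We write $\D$ for the unit disk and $\T$ for the unit circle. For
$z,w\in\C^n$, put $z\cdot w:=\sum z_kw_k$, and let $|z|$ be the Euclidean
norm. The vector $(\partial\rho/\partial z_k)_k$ is denoted by
$\partial\rho$, or by $\rho'$ when $\rho$ is holomorphic.

\begin{defn}
For a domain $D\subset\C^n$ and $z,w\in D$, the Carath\'eodory
pseudodistance, the Green function and the Lempert function are
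\begin{align*}
c_D^*(z,w)&:=\sup\{|F(w)|:F\in\O(D,\D),\ F(z)=0\},\\
g_D(z,w)&:=\sup\{v(w):v\in PSH(D),\ v<0,\ v(x)\le\log|x-z|+O(1)\},\\
l_D(z,w)&:=\inf\{|\alpha|:\exists\varphi\in\O(\D,D),\
\varphi(0)=z,\ \varphi(\alpha)=w\}.
\end{align*}
We call $D$ a Lempert domain if it is taut and $c_D^*=l_D$.
\end{defn}

Since $\log c_D^*\le g_D\le\log l_D$, the three invariants agree on a
Lempert domain, and its Green function is symmetric.

\begin{defn}
A domain is $\C$-convex if its nonempty intersections with complex lines
are connected and simply connected. A domain $D$ is a retract of a domain
$\Omega$, of any dimension, if there are holomorphic maps
$\iota:D\to\Omega$ and $\pi:\Omega\to D$ with
$\pi\circ\iota=\mathrm{id}_D$.
\end{defn}

Lempert proved that bounded convex domains and strongly linearly convex
domains are Lempert domains \cite{L1,L2,L3}. This has been extended to
bounded $\C$-convex domains under weaker and weaker assumptions on the
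boundary \cite{Ja,E3,Gu}.

Much of the interest of the symmetrized polydisks $\G_n$ comes from the
converse problem: does the equality of the invariants always come from
convexity in some coordinates? The domain $\G_2$ is a Lempert domain
\cite{AY,Co} which cannot be exhausted by domains biholomorphic to convex
ones \cite{Co,E1}. For $n\ge3$ the equality is lost \cite{NPZ1}, and
Thomas, Trao and Zwonek showed that already $\log c^*_{\G_n}$ and
$g_{\G_n}$ differ \cite{TTZ}. But $\G_2$ turned out to be $\C$-convex
\cite{NPZ2}. The tetrablock was the next example. It was asked in
\cite{EKZ} whether it is biholomorphic to a $\C$-convex domain, or can be
exhausted by such domains, and it too is $\C$-convex \cite{Zw}. The same
holds for the most recent examples, the pentablock and the hexablock. In
fact all four are exhausted by strongly linearly convex domains
\cite{PZ,E2}.

One is thus led to ask whether every Lempert domain can be obtained from
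$\C$-convex ones. We give this question a generous meaning.

\begin{defn}
Let $\E$ be the smallest class of domains, of all dimensions, which
contains the $\C$-convex domains and has the following properties.
\begin{enumerate}
\item[(i)] The product of two domains of $\E$ is in $\E$.
\item[(ii)] A retract of a domain of $\E$ is in $\E$. In particular,
$\E$ is biholomorphically invariant.
\item[(iii)] If $D$ is taut, $D_k\subset D$, $D_k\in\E$, and each compact
subset of $D$ lies in $D_k$ for all large $k$, then $D\in\E$.
\end{enumerate}
\end{defn}

In dimension one, Lempert domains are simply connected (see \cite{NZ}), so
they belong to $\E$. In all other dimensions the answer is negative.

\begin{theorem}\label{main}
Let $n\ge2$, let $G\subset\C^n$ be a bounded convex domain and let
$L\subset G$ be compact. There is a starlike, strongly pseudoconvex domain
$D$ with real analytic boundary, $L\subset D\Subset G$, such that $D$ and
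all domains sufficiently close to it in the $\mathcal C^2$ topology are
Lempert domains which do not belong to $\E$.
\end{theorem}

We know of no earlier Lempert domain shown to lie outside $\E$. The
corresponding step from convex to strongly linearly convex domains is due
to Pflug and Zwonek \cite{PZ}. The recent preprint \cite{X} gives a
criterion for a manifold to be biholomorphic to a smoothly bounded strongly
linearly convex domain; our arguments are independent of it.

Theorem \ref{main} needs a new source of Lempert domains. Fix
$r\in\mathcal C^2(\C^n)$ with positive definite real Hessian, such that
$K:=\{r<0\}$ is bounded and contains $0$. Fix a ball
$B:=\{|z|<R\}\supset\overline K$, and points $b_1,\dots,b_m\in\partial K$
such that the vectors $a_j:=\partial r(b_j)$ are \emph{pairwise linearly
independent over $\C$}. A real function
$\rho_0\in\mathcal C^2(\overline B)$ and functions
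$F_1,\dots,F_m\in\O(B)\cap\mathcal C^2(\overline B)$ are called
\emph{$\eps$-admissible} if
$$
\|\rho_0-r\|_{\mathcal C^2(\overline B)}\le\eps,\qquad
\|F_j-a_j\cdot(z-b_j)\|_{\mathcal C^2(\overline B)}\le\eps\quad(1\le j\le m).
$$
We then put $\rho_j:=2\Re F_j$ for $1\le j\le m$, and
$$
u_N:=\frac1N\log\sum_{j=0}^me^{N\rho_j},\quad
u_\infty:=\max_{0\le j\le m}\rho_j,\quad
D_N:=\{z\in B:u_N(z)<0\}.
$$
So $D_\infty$ is a strongly convex domain with at most $m$ small caps
removed. The functions $u_N$ decrease to $u_\infty$, and the $D_N$ increase
to $D_\infty$.

\begin{theorem}\label{caps}
There are $\eps>0$ and $N_0$, depending only on $r$, $B$ and the $b_j$,
such that for all $\eps$-admissible data and all $N_0\le N\le\infty$, the
set $D_N$ is a starlike Lempert domain. It is strongly pseudoconvex when
$N<\infty$.
\end{theorem}

The proof occupies Sections \ref{disks} and \ref{inverse}. To tell these
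domains apart from those of $\E$, we use an invariant form of the Koebe
theorem.

\begin{defn}
A domain $\Omega\subset\C^k$ has property {\rm (S)} if there is a
holomorphic map $S:\Omega\times\C^k\to\C^k$, homogeneous of degree two in
the second variable, such that for every $\psi\in\O(\D,\Omega)$ there is
$f\in\O(\frac14\D,\Omega)$ with
$$
f(0)=\psi(0),\qquad f'(0)=\psi'(0),\qquad f''(0)=S(\psi(0),\psi'(0)).
$$
\end{defn}

\begin{prop}\label{spray}
Every $\C$-convex domain has property {\rm (S)}, and this property is
preserved by the operations {\rm (i)--(iii)}. Hence every domain of $\E$
has it.
\end{prop}

In Section \ref{faces} we show that five faces can be incompatible with
(S). For instance, for all small $\delta>0$, the set of points $z$ of the
unit ball of $\C^2$ such that
\begin{equation}\label{example}
\Re(z_1+\delta z_2^2)<1-\delta,\qquad
\Re(z_1+jz_2)<\sqrt{1+j^2}-\delta\quad(1\le j\le4)
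\end{equation}
is a Lempert domain outside $\E$.

Several ingredients are classical. Finding a left inverse as the zero of a
family of support functions is Lempert's idea. The variational treatment
of extremal disks goes back to Poletsky \cite{Po} and to Royden and Wong
\cite{RW}; see \cite[Chapter 11]{JP}. The Koebe estimate for $\C$-convex
domains is taken from \cite{NPZ3}. That four foliations of a surface
determine a projective connection is well known in web geometry \cite{GL}.
The main new point is Lemma \ref{corona}. The natural support functions of
$D_N$ along an extremal disk do not depend holomorphically on the
parameter, and we correct them, one disk at a time, by means of the corona
theorem.

\section{Proof of Proposition \ref{spray}}

\noindent\emph{$\C$-convex domains.} We show that $S=0$ works, with
$f(\zeta)=\psi(0)+\zeta\psi'(0)$. Suppose that $b:=f(t)\notin\Omega$. A
$\C$-convex domain is linearly convex, and its images under nonzero linear
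functionals are simply connected \cite[Theorems 2.3.9 and 2.3.6]{APS}. So
there is a linear functional $\ell$ such that $\ell(\Omega)$ is a simply
connected domain omitting $\ell(b)$. The Schwarz lemma and the Koebe
theorem give
$$
|\ell(\psi'(0))|\le4|\ell(b)-\ell(\psi(0))|=4|t|\,|\ell(\psi'(0))|.
$$
The middle term is not zero, so $|t|\ge1/4$.

\medskip
\noindent\emph{Products and retracts.} For a product, work in each factor
separately. If $D$ is a retract of $\Omega$, put
$$
S_D(x,v):=\pi'(\iota(x))\,S_\Omega\big(\iota(x),\iota'(x)v\big)
+\pi''(\iota(x))\big(\iota'(x)v,\iota'(x)v\big).
$$
Given $\psi\in\O(\D,D)$, let $f$ be associated with $\iota\circ\psi$ in
$\Omega$. Then $\pi\circ f$ has the required $2$-jet.

\medskip
\noindent\emph{Exhaustions.} Let $D$ and $D_k$ be as in (iii), where $D_k$
has property (S) with the map $S_k$. Let $L\subset D$ be compact. There is
$\tau>0$ such that the disks $\zeta\mapsto x+\zeta v$, with $x\in L$ and
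$|v|\le\tau$, lie in $D_k$ for all large $k$. By tautness, the associated
maps $f$ form a relatively compact subset of $\O(\frac14\D,D)$. Hence the
$S_k$ are locally uniformly bounded, and we may assume that they converge
to a map $S$.

Let $\psi\in\O(\D,D)$ and $0<t<1$. The disk $\psi(t\,\cdot)$ lies in $D_k$
for large $k$. A limit of the associated maps is an element of
$\O(\frac14\D,D)$ with $2$-jet
$\big(\psi(0),t\psi'(0),t^2S(\psi(0),\psi'(0))\big)$. Let $t\to1$ and use
tautness again. \qed

\section{Proof of Theorem \ref{caps}: the extremal disks}\label{disks}

In this section and the next, $c\in(0,1]$ and $C$ denote positive constants
which depend only on $r$, $B$ and the $b_j$, and so do the constants
implied by $O(\cdot)$. It is essential that they depend neither on $\eps$,
once it is small, nor on $N$, once it is large. Until the end of the proof,
$N$ is finite, $u:=u_N$ and $D:=D_N$.

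For $1\le j\le m$, put
$$
Q_j(y,x):=F_j(x)-F_j(y)-F_j'(y)\cdot(x-y).
$$
If $\eps$ is small, then for $x,y\in\overline B$, $\xi\in\C^n$ and
$i\ne j$,
\begin{gather}
\rho_0(x)-\rho_0(y)\ge2\Re\big(\partial\rho_0(y)\cdot(x-y)\big)+c|x-y|^2,
\label{convex}\\
|Q_j(y,x)|\le C\eps|x-y|^2,\qquad |F_j'(y)\cdot\bar a_j|\ge c,
\label{remainder}\\
|\xi|\le C\big(|\xi\wedge F_i'(y)|+|\xi\wedge F_j'(y)|\big).
\label{indep}
\end{gather}
The last inequality is where the independence of $a_i$ and $a_j$ enters.
Moreover $\rho_0(y)-\rho_j(y)\ge c|y-b_j|^2-3\eps$, so for small $\eps$,
\begin{equation}\label{disjoint}
\text{the sets }U_j:=\{y\in\overline B:\rho_j(y)>\rho_0(y)\}
\text{ are pairwise disjoint.}
\end{equation}
We also take $\eps$ so small that $\rho_0>0$ on $\partial B$. Then
$D\subset D_\infty\Subset B$.

Let $\theta_j:=e^{N\rho_j}/\sum_ie^{N\rho_i}$ for $0\le j\le m$, so that
$\partial u=\sum\theta_j\partial\rho_j$. The function
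$t\mapsto\frac1N\log\sum e^{Nt_j}$ is convex and increasing in each
variable. Hence $u$ is plurisubharmonic, and
\begin{equation}\label{mean}
u(x)-u(y)\ge\sum_{j=0}^m\theta_j(y)\big(\rho_j(x)-\rho_j(y)\big).
\end{equation}
By convexity of $r$, we have $\rho_j(0)\le r(0)+2\eps$ for all $j$. So
$u(0)\le r(0)/2<0$ when $\eps$ is small and $N$ is large. Taking $x=0$ in
\eqref{convex}, \eqref{remainder} and \eqref{mean} gives
$2\Re(\partial u(y)\cdot y)\ge u(y)-u(0)-C\eps$. Therefore, for small
$\eps$,
\begin{equation}\label{star}
\Re\big(\partial u(y)\cdot y\big)\ge c
\quad\text{if }y\in\overline B\text{ and }u(y)\ge0.
\end{equation}
It follows that $D$ is a starlike domain and that $du\ne0$ on
$\partial D$. Since $\sum e^{N\rho_j}$ is strictly plurisubharmonic, $D$ is
strongly pseudoconvex. Both $D$ and $D_\infty$ are taut, being relatively
compact sublevel sets of continuous plurisubharmonic functions.

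Fix distinct points $z,w\in D$. We must prove that
$c_D^*(z,w)\ge l_D(z,w)$. This is clear if $l_B(z,w)=l_D(z,w)$, because
$c^*_D\ge c_B^*=l_B$. Otherwise, it is enough to prove that
\begin{equation}\label{goal}
c_D^*(z,w)\ge\sigma\quad\text{whenever}\quad l_B(z,w)<\sigma<l_D(z,w).
\end{equation}
Fix such a $\sigma$. No disk in $D$ sends $0$ to $z$ and $\sigma$ to $w$,
and we shall use a disk which leaves $D$ as little as possible.

Functions in Hardy spaces are identified with their boundary values.
Integrals are taken over $\T$ for the normalized measure, and relations on
$\T$ hold almost everywhere. The variable in $\overline\D$ is $\zeta$.

\begin{lemma}\label{multipliers}
There are $f\in\O(\D,B)$ with $f(0)=z$, $f(\sigma)=w$, and nonnegative
functions $\mu,\la\in L^1(\T)$, with $\mu\not\equiv0$, such that
$$
h:=\zeta\big(\mu\,\partial u(f)+\la\bar f\,\big)\in H^1(\C^n).
$$
Moreover $\mu=0$ where $u(f)\le0$, and $\la=0$ where $|f|<R$.
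\end{lemma}

\begin{proof}
Let $\mathcal B$ be the closed ball of radius $R$ in $H^\infty(\C^n)$, and
let $\mathcal A$ be the set of $\varphi\in\mathcal B$ with $\varphi(0)=z$
and $\varphi(\sigma)=w$. Elements of $\mathcal A$ map $\D$ into $B$. Since
$\sigma>l_B(z,w)$, there is $\varphi_0\in\mathcal A$ with
$\|\varphi_0\|_\infty<R$.

The function $\Psi:=(\max(u,0))^2$ is plurisubharmonic and of class
$\mathcal C^1$. Thus
$$
I(\varphi):=\int\Psi(\varphi)=\sup_{0<t<1}\int\Psi(\varphi(t\zeta))
$$
is lower semicontinuous on $\mathcal A$ for locally uniform convergence,
and attains its minimum at some $f$. If $I(f)=0$, then $u\circ f\le0$ in
$\D$. The maximum principle then gives $f(\D)\subset D$, contrary to
$\sigma<l_D(z,w)$. So $I(f)>0$.

Put $W:=\partial\Psi(f)\in L^\infty(\T,\C^n)$. As $\mathcal A$ is convex,
we have $\Re\int W\cdot(\varphi-f)\ge0$ for all $\varphi\in\mathcal A$.
Hence the convex set
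$$
\Big\{\big(\varphi(0)-z,\ \varphi(\sigma)-w,\ t\big):\
\varphi\in\mathcal B,\ t>\Re\int W\cdot(\varphi-f)\Big\}
\subset\C^{2n}\times\mathbb R
$$
misses the origin, and some nonzero real linear form is nonnegative on it.
By perturbing $\varphi_0$, we see that the projection of this set to
$\C^{2n}$ is a neighborhood of $0$. So the coefficient of $t$ in the form
is positive, and we may take it to be $1$. By the Cauchy formula, there are
therefore $\omega_0,\omega_1\in\C^n$ such that $f$ minimizes
$\Re\int W_1\cdot\varphi$ over all of $\mathcal B$, where
$$
W_1:=W+\omega_0+\frac{\zeta\,\omega_1}{\zeta-\sigma}.
$$

We now apply the usual duality \cite[Chapter IV, \S1]{Ga}. The space
$H^\infty(\C^n)$ is the dual of $L^1(\C^n)/H_0^1(\C^n)$, so the minimum is
$-R\operatorname{dist}_{L^1}(W_1,H_0^1)$. This distance is attained at some
$H\in H_0^1(\C^n)$. Indeed, a minimizing sequence has a weak-$*$ cluster
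point among measures, which lies in $H_0^1(\C^n)$ by the theorem of F. and
M. Riesz. Thus
$$
\Re\int(W_1-H)\cdot f=-R\int|W_1-H|.
$$
Since $|f|\le R$, this forces $W_1-H=-\la_0\bar f$, where
$\la_0:=|W_1-H|/R$ vanishes wherever $|f|<R$. In other words,
$$
W+\la_0\bar f=H-\omega_0-\frac{\zeta\,\omega_1}{\zeta-\sigma}.
$$
Multiply by $(\zeta-\sigma)(1-\sigma\zeta)$, which equals
$\zeta|1-\sigma\zeta|^2$ on $\T$. The right-hand side becomes an element of
$H^1(\C^n)$. The lemma follows, with
$\mu:=2|1-\sigma\zeta|^2\max(u(f),0)$ and $\la:=|1-\sigma\zeta|^2\la_0$.
\end{proof}

\section{Proof of Theorem \ref{caps}: the left inverse}\label{inverse}

With the notation of Lemma \ref{multipliers}, define on $\T$
$$
p_j:=\mu\,\theta_j(f)\quad(0\le j\le m),\qquad s:=p_0+\la,\qquad
p:=\mu+\la=s+\sum_{j=1}^mp_j.
$$
Thus $s$ is the weight of the strongly convex constraints, and
\begin{equation}\label{h}
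\bar\zeta h=p_0\,\partial\rho_0(f)+\la\bar f+\sum_{j=1}^mp_jF_j'(f).
\end{equation}
By \eqref{star} and the last assertion of Lemma \ref{multipliers},
\begin{equation}\label{size}
cp\le\Re(\bar\zeta\,h\cdot f)\le|h\cdot f|\le R|h|\le Cp\quad\text{on }\T.
\end{equation}
In particular $h\cdot f$ is a nonzero element of $H^1$, and $p>0$ almost
everywhere.

We need two lemmas, which are proved at the end of the section. The first
is a standard fact. For $|\alpha|\le1$ let
$M_\alpha(\zeta):=(\zeta-\alpha)/(1-\bar\alpha\zeta)$; this is a unimodular
constant when $|\alpha|=1$.

\begin{lemma}\label{zero}
Let $\phi\in H^1$, $\phi\not\equiv0$, and suppose that
$\Re(\bar\zeta\phi)\ge\eta$ on $\T$ for a constant $\eta\ge0$.
\begin{enumerate}
\item If $\eta>0$, then $\phi$ has exactly one zero in $\D$, and it is
simple.
\item In all cases $\phi=M_\alpha P$, where $|\alpha|\le1$ and $P$ is
outer.
\end{enumerate}
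\end{lemma}

\begin{lemma}\label{corona}
There are $q_1,\dots,q_m\in H^1$ such that $|q_j-\zeta p_j|\le Cs$ on $\T$.
\end{lemma}

Granting these, define a holomorphic function on $\D\times D$ by
$$
\Phi(\zeta,x):=h(\zeta)\cdot(x-f(\zeta))
+\sum_{j=1}^mq_j(\zeta)\,Q_j(f(\zeta),x).
$$
Then $\Phi(\cdot,x)\in H^1$ for each $x$, and
$\Phi(0,z)=\Phi(\sigma,w)=0$. By \eqref{h}, on $\T$,
\begin{multline*}
\bar\zeta\,\Phi(\zeta,x)=p_0\,\partial\rho_0(f)\cdot(x-f)
+\la\bar f\cdot(x-f)\\
+\sum_{j=1}^mp_j\big(F_j(x)-F_j(f)\big)
+\sum_{j=1}^m(\bar\zeta q_j-p_j)\,Q_j(f,x).
\end{multline*}
Note that $2\Re(\bar f\cdot(x-f))=|x|^2-|f|^2-|x-f|^2$. So \eqref{convex},
\eqref{remainder} and Lemma \ref{corona} give
\begin{multline*}
2\Re\big(\bar\zeta\,\Phi(\zeta,x)\big)\le
\sum_{j=0}^mp_j\big(\rho_j(x)-\rho_j(f)\big)\\
+\la(|x|^2-R^2)-(c-C\eps)\,s\,|x-f|^2.
\end{multline*}
We make our last restriction on $\eps$, namely $C\eps\le c$. By
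\eqref{mean}, and because $\mu\,u(f)\ge0$, we obtain for all $x\in D$
\begin{equation}\label{negative}
2\Re\big(\bar\zeta\,\Phi(\zeta,x)\big)\le\mu\,u(x)+\la(|x|^2-R^2)<0
\quad\text{on }\T.
\end{equation}

Let $\eta>0$. By Lemma \ref{zero}(1), the function
$\zeta\mapsto\eta\zeta-\Phi(\zeta,x)$ has a unique zero $\Lambda_\eta(x)$
in $\D$, which is simple. By the implicit function theorem,
$\Lambda_\eta\in\O(D,\D)$. Clearly $\Lambda_\eta(z)=0$. The function
$\Phi(\cdot,w)$ vanishes at $\sigma$, and by \eqref{negative} it does not
vanish identically. So Hurwitz's theorem shows that
$\Lambda_\eta(w)\to\sigma$ as $\eta\to0$. This proves \eqref{goal}, and
$D_N$ is a Lempert domain for finite $N\ge N_0$.

Finally, $D_\infty$ is the increasing union of the $D_N$, so it is
starlike. By Montel's theorem,
$$
l_{D_\infty}\le\lim_Nl_{D_N}=\lim_Nc^*_{D_N}=c^*_{D_\infty}.
$$
This completes the proof of Theorem \ref{caps}. \qed

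\begin{proof}[Proof of Lemma \ref{zero}]
(1) The function
$\psi:=(\phi-\phi(0))/\zeta+\overline{\phi(0)}\,\zeta$ belongs to $H^1$ and
has the same real part on $\T$ as $\bar\zeta\phi$. So $\Re\psi\ge\eta$ in
$\D$. On the circle $|\zeta|=t$ we get
$$
\Re(\phi/\zeta)\ge\eta-|\phi(0)|(t^{-1}-t),
$$
which is positive for $t$ near $1$. The argument principle concludes.

(2) For $\tau>0$, let $\alpha_\tau$ be the zero of $\phi+\tau\zeta$ given
by (1). The function
$$
\frac{\phi+\tau\zeta}{(\zeta-\alpha_\tau)(1-\bar\alpha_\tau\zeta)}\in H^1
$$
has positive real part on $\T$, hence in $\D$. Let $\tau\to0$ along a
sequence for which $\alpha_\tau\to\alpha$. We find that
$\phi=M_\alpha(1-\bar\alpha\zeta)^2\psi_0$, where $\psi_0\not\equiv0$ is
holomorphic in $\D$ and $\Re\psi_0\ge0$. Nonzero holomorphic functions with
nonnegative real part are outer \cite[Chapter II, \S4]{Ga}, and this
applies to both $\psi_0$ and $1-\bar\alpha\zeta$.
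\end{proof}

\begin{proof}[Proof of Lemma \ref{corona}]
For $1\le j\le m$, let $E_j:=\{p_j>s\}\subset\T$. On $E_j$ we have
$\theta_j(f)>\theta_0(f)$, that is, $f\in U_j$. By \eqref{disjoint}, the
$E_j$ are pairwise disjoint. Therefore \eqref{h} gives
\begin{equation}\label{onE}
h=\zeta p_jF_j'(f)+O(s)\quad\text{and}\quad p_j\le p\le(m+1)p_j
\qquad\text{on }E_j,
\end{equation}
while $p\le(m+1)s$ outside the union of the $E_j$.

Let $A_j$ be an outer function whose modulus is $s/p_j$ on $E_j$ and $1$ on
$\T\setminus E_j$. Then $|A_j|\le1$. Also $1/A_j\in H^\infty$, because
$\theta_0/\theta_j$ has a positive minimum on $\overline B$; the size of
this minimum will not matter. We claim that
\begin{equation}\label{claim}
\max(|A_i|,|A_j|)\ge c\quad\text{in }\D,\qquad i\ne j.
\end{equation}

By \eqref{size} and Lemma \ref{zero}(2), $h\cdot f=M_\alpha P$ with $P$
outer and $cp\le|P|\le Cp$ on $\T$. Put $k:=h/P$. Since $P$ is outer and
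$|k|\le C$ on $\T$, we have $k\in H^\infty(\C^n)$. From
$k\cdot f=M_\alpha$ we get
$$
|k|\ge|M_\alpha|/R\quad\text{in }\D.
$$
On the other hand, $|k\wedge F_j'(f)|\le C|A_j|$ on $\T$. This follows from
\eqref{onE} on $E_j$, and it is trivial elsewhere. By the maximum principle
for $(k\wedge F_j'(f))/A_j$, the same inequality holds in $\D$. Now
\eqref{indep} yields
$$
\max(|A_i|,|A_j|)\ge c\,|M_\alpha|\quad\text{in }\D.
$$
This proves \eqref{claim} where $|M_\alpha|\ge1/2$. Any other point $\zeta$
is at pseudohyperbolic distance at most $1/2$ from a point $\zeta'$ with
$|M_\alpha(\zeta')|=1/2$. Harnack's inequality for the nonnegative harmonic
function $-\log|A_i|$ gives $|A_i(\zeta)|\ge|A_i(\zeta')|^3$, and likewise
for $A_j$. So \eqref{claim} holds everywhere, with a smaller $c$.

Put $A_j^*:=\prod_{i\ne j}A_i$. By \eqref{claim}, $|A_j|+|A_j^*|\ge c^m$ in
$\D$. Carleson's corona theorem (\cite{Ca}, \cite[Chapter VIII]{Ga}) gives
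$v_j,v_j^*\in H^\infty$ with $v_jA_j+v_j^*A_j^*=1$, whose norms are bounded
in terms of $c^m$ alone. The function $\chi_j:=v_j^*A_j^*$ then satisfies
$$
|\chi_j|\le C,\qquad|1-\chi_j|\le C|A_j|,\qquad
|\chi_j|\le C|A_i|\quad(i\ne j).
$$
Define
$$
q_j:=\chi_j\,\frac{h\cdot\bar a_j}{F_j'(f)\cdot\bar a_j}.
$$
By \eqref{remainder}, $q_j\in H^1$, and $|q_j|\le C|\chi_j|\,p$ on $\T$.

On $E_j$, formula \eqref{onE} shows that
$q_j-\zeta p_j=(\chi_j-1)\zeta p_j+O(s)$. This is $O(s)$, since
$|A_j|p_j=s$ there. Off $E_j$ we have $p_j\le s$, so it remains to see that
$|q_j|\le Cs$. On $E_i$ with $i\ne j$, we have $|q_j|\le C|A_i|p_i=Cs$.
Outside all the $E_i$, we have $|q_j|\le Cp\le Cs$.
\end{proof}

\section{Levi-flat faces and the proof of Theorem \ref{main}}\label{faces}

A single Levi-flat piece of the boundary imposes an equation on the map $S$
throughout the domain.

\begin{lemma}\label{face}
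Let $D$ be a bounded domain which has property {\rm (S)} with the map $S$.
Let a function $F$ and a vector field $X$ be holomorphic near
$\overline D$, with $\Re F<0$ on $D$ and $F'\cdot X\equiv0$. Suppose that
some $b\in\partial D$ with $F'(b)\ne0$ has a neighborhood $V$ such that
$D\cap V=\{\Re F<0\}\cap V$. Then
$$
T(x):=F''(x)\big(X(x),X(x)\big)+F'(x)\cdot S\big(x,X(x)\big)=0
\quad\text{for all }x\in D.
$$
\end{lemma}

\begin{proof}
Choose $\tau>0$ and a ball $V'\subset V$ around $b$ such that the integral
curve $\psi_x$ of $\tau X$ starting at any $x\in V'$ is defined on $\D$ and
stays in $V$. The function $F$ is constant along $\psi_x$, so
$\psi_x(\D)\subset D$ when $x\in D\cap V'$. Let $f$ be associated with
$\psi_x$ by property (S). Then $(F\circ f)''(0)=\tau^2T(x)$, and $F\circ f$
maps $\frac14\D$ into the left half-plane. Carath\'eodory's inequality for
the Taylor coefficients of such a function gives
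$$
\tau^2|T(x)|\le64\,|\Re F(x)|,\qquad x\in D\cap V'.
$$
So $T$, extended by zero to $V'\setminus D$, is continuous on $V'$. By
Rad\'o's theorem it is holomorphic on $V'$. It vanishes on the nonempty
open set $V'\cap\{\Re F>0\}$, hence on $V'$, and hence on $D$.
\end{proof}

Let now $n\ge2$, and let $r$, $K$, $B$ be as in the introduction. Put
$$
\ell_j(z):=z_1+jz_2\quad(1\le j\le4),\qquad\ell_5(z):=z_1.
$$
Let $b_j$ be the point of $\overline K$ where $\Re\ell_j$ is largest. Then
$a_j\cdot z=\kappa_j\ell_j(z)$ with $\kappa_j>0$, so the $a_j$ are pairwise
linearly independent. Write $\beta$ for the second coordinate of $b_5$. For
$\delta>0$, take $\rho_0:=r$ and
\begin{equation}\label{five}
\begin{aligned}
F_j(z)&:=\kappa_j\big(\ell_j(z-b_j)+\delta\big),\qquad1\le j\le4,\\
F_5(z)&:=\kappa_5\big(\ell_5(z-b_5)+\delta+\delta(z_2-\beta)^2\big).
\end{aligned}
\end{equation}
When $K$ is the unit ball of $\C^2$, the domain $D_\infty$ is the one
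described by \eqref{example}.

\begin{prop}\label{nospray}
For all small $\delta>0$, the domain $D_\infty$ defined by \eqref{five} is
a Lempert domain without property {\rm (S)}. Moreover, there is a compact
set $L_0\subset D_\infty$ such that no domain $D'$ with
$L_0\subset D'\subset D_\infty$ has property {\rm (S)}.
\end{prop}

\begin{proof}
For small $\delta$ the data are $\eps$-admissible, so $D_\infty$ is a
Lempert domain by Theorem \ref{caps}.

Each of the five faces occurs in $\partial D_\infty$. Indeed,
$\rho_j(0)<0<\rho_j(b_j)$, so $\rho_j$ vanishes at a point $b$ of the open
segment from $0$ to $b_j$. There $\rho_0(b)<0$, so $b\in U_j$. By
\eqref{disjoint}, $\rho_i(b)\le\rho_0(b)<0$ for $i\ne j$. Thus $D_\infty$
coincides with $\{\Re F_j<0\}$ near $b$.

Suppose that $D_\infty$ has property (S), with $S=(S_1,\dots,S_n)$. For
$t\in\C$ and $x\in D_\infty$, put
$$
v_t:=(-t,1,0,\dots,0),\qquad\Pi_x(t):=S_1(x,v_t)+t\,S_2(x,v_t).
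$$
Then $\Pi_x$ is a polynomial of degree at most three. For $1\le j\le4$,
Lemma \ref{face} applied to $F_j$ and the constant field $v_j$ gives
$\Pi_x(j)=0$. So $\Pi_x\equiv0$. Applied to $F_5$ and the field
$X(x):=v_{2\delta(x_2-\beta)}$, the lemma gives
$$
2\delta+\Pi_x\big(2\delta(x_2-\beta)\big)=0,
$$
which is a contradiction.

If there were no set $L_0$ as in the statement, the taut domain $D_\infty$
could be exhausted, in the sense of (iii), by domains with property (S). By
Proposition \ref{spray} it would then have this property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $0\in L$. Choose real affine functions $\gamma_i$,
finite in number, with $L\subset\{\max_i\gamma_i<0\}\Subset G$. For large
$M$, the function
$$
r:=\sum_ie^{M\gamma_i}+|z|^2/M-1
$$
is real analytic, has positive definite Hessian, and satisfies
$L\subset K\Subset G$. Use the data \eqref{five}. As $\delta\to0$, the
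function $\rho_j$ tends to $2\Re(a_j\cdot(z-b_j))\le r$. So we can fix
$\delta$ such that Proposition \ref{nospray} applies and
$L\subset D_\infty$. Then fix a finite $N\ge N_0$ with
$L\cup L_0\subset D_N$, and put $D:=D_N$. This domain is starlike and
strongly pseudoconvex, and its boundary is real analytic.

A domain $D'$ which is $\mathcal C^2$-close to $D$ can be written as
$$
D'=\Big\{z\in B:\ \sum_{j=0}^5e^{N\rho_j}+\eta<1\Big\},
$$
where $\eta$ is small in $\mathcal C^2(\overline B)$. This is the domain
$D_N$ built from the same $F_j$, with $\rho_0=r$ replaced by
$\frac1N\log(e^{Nr}+\eta)$. For small $\eta$ these data are still
$\eps$-admissible, so $D'$ is a Lempert domain by Theorem \ref{caps}.

The sum $\sum e^{N\rho_j}$ is less than $1$ on $L_0$ and greater than $1$
on $\overline B\setminus D_\infty$, and both sets are compact. So
$L_0\subset D'\subset D_\infty$ for small $\eta$. By Proposition
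\ref{nospray}, $D'$ does not have property (S). By Proposition \ref{spray},
$D'\notin\E$.
\end{proof}

\begin{rem}
The first two steps in the proof of Proposition \ref{spray} apply as well
when $\Omega$ is a convex domain in a complex Banach space, the functional
$\ell$ being given by the Hahn--Banach theorem. So the domains of Theorem
\ref{main} are not retracts of convex domains of infinite dimension either.
\end{rem}

\end{document}
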